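\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\DeclareMathOperator*{\Ex}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\nxt}{next}
\newcommand{\one}{\mathbf{1}}

\title{Coin Flipping without Broadcast and the Round Complexity of Byzantine Agreement in the Full-Information Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A classical theorem of Karlin and Yao, and of Chor, Merritt and Shmoys, states that an $r$-round Byzantine agreement protocol fails with probability at least $(Cr)^{-r}$ when a constant fraction of the $n$ players is faulty. Protocols that can keep secrets attain this bound. We show that in the full-information model no protocol does: a static coalition, even a uniformly random one, causes failure with probability $2^{-O(r)}$. Agreement with high probability therefore takes $\Theta(\log n)$ rounds.

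More generally, $t\ge 6r$ faulty players cause failure with probability $\Omega\bigl(\frac{t}{n\log^3(n/t)}\bigr)^r$, and this holds for any protocol that tries to produce a common random bit. Together with a matching protocol, this shows that the number of rounds needed for error $\epsilon\le 1/n$ is $\Theta\bigl(\min\bigl\{t,\frac{\log(1/\epsilon)}{\log(n/t)}\bigr\}\bigr)$ for every $t<n/3$. For a wide range of parameters we also determine the leading constant, which is $1$.

The main tool is a theorem about coalitions over arbitrary product distributions. A random coalition can move the input of any Boolean function onto the function's boundary, according to a distribution that does not depend on the coalition. This lets the same coalition attack in every round.
\end{abstract}

\section{Introduction}

How many rounds do $n$ players need in order to agree on a bit, if some of them cheat and nothing can be hidden from the cheaters? In the collective coin-flipping problem of Ben-Or and Linial~\cite{BL}, all messages are broadcast. Agreement is then automatic, and the only concern is bias. Kahn, Kalai and Linial~\cite{KKL} showed that $o(n)$ players can bias any function of $n$ uniform bits. Russell, Saks and Zuckerman~\cite{RSZ} extended this to several rounds, and Filmus, Hambardzumyan, Hatami, Hatami and Zuckerman~\cite{FHHHZ} to arbitrarily biased bits. The single-round statement for arbitrary alphabets, conjectured by Friedgut, was proved recently~\cite{CG,F}.

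A principal use of collective coins is Byzantine agreement, where the broadcast channel is the very thing being constructed. In this paper we therefore study coalitions in point-to-point networks. The players communicate in synchronous rounds, with no bound on the length of the messages. A \emph{static} adversary selects a coalition of at most $t$ players before the execution begins. It is computationally unbounded and has \emph{full information}: in each round it sees what the honest players send, and only then chooses the coalition's messages. A faulty player may send different messages to different recipients.

In \emph{Byzantine agreement}, each player has an input bit and produces an output bit. All honest outputs must be equal, and if all honest inputs are $b$, the outputs must be $b$. The \emph{error} of a protocol is the largest probability, over inputs and adversaries, that one of these conditions fails. For $t<n/3$, deterministic protocols need exactly $t+1$ rounds~\cite{PSL,FL}. Randomization helps a great deal. Ben-Or, Pavlov and Vaikuntanathan~\cite{BPV} and Goldwasser, Pavlov and Vaikuntanathan~\cite{GPV} tolerate a constant fraction of faults in $O(\log n)$ expected rounds.

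In the other direction, Karlin and Yao~\cite{KY} and Chor, Merritt and Shmoys~\cite{CMS} proved that every protocol with $r\le t$ rounds has error at least $\Omega(\frac{t}{nr})^r$. For $t=\Omega(n)$ this is $(Cr)^{-r}$, so error $1/n$ requires $\Omega(\log n/\log\log n)$ rounds. Whether the error can really decay faster than exponentially was a long-standing question. Ghinea, Goyal and Liu-Zhang~\cite{GGL} showed that it can, using threshold signatures, and Ghinea, Klasovit\'a and Liu-Zhang~\cite{GKL} removed the trusted setup. These protocols rely on secrets. In the full-information model, much stronger lower bounds are known when the adversary corrupts adaptively~\cite{BB,E}, and there are refined bounds for the first two rounds~\cite{CHMOS}. For static adversaries, we know of no earlier improvement on the rate $(Cr)^{-r}$.

Our first theorem removes the factor $r^{-r}$. It applies to a task weaker than both agreement and coin flipping. Call a protocol without inputs a \emph{$p$-coin} if, when there are no faults, all players output $0$ with probability at least $p$, and all output $1$ with probability at least $p$. No resistance to bias is required.

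\begin{theorem}\label{thm:coin}
There is an absolute constant $c>0$ with the following property. Let $1\le r\le t/6$ and $t\le n/3$. Against every $r$-round $p$-coin, a uniformly random coalition of $t$ players can make two honest players disagree with probability at least
\[
p\cdot\left(\frac{c\,t}{n\log^3(n/t)}\right)^{r}.
\]
\end{theorem}

\begin{theorem}\label{thm:BA}
Under the same assumptions, every $r$-round Byzantine agreement protocol has error at least $\frac14\bigl(\frac{ct}{n\log^3(n/t)}\bigr)^r$. In particular, for $t=\Omega(n)$ the error is at least $2^{-O(r)}$.
\end{theorem}

Against a uniformly random coalition, a \emph{deterministic} protocol has error at most $(8t/n)^{r-3}$ (see Section~\ref{sec:committee}). Thus, in the full-information model, tossing coins throughout the execution achieves little more than shuffling the players once at the start. When the error is small, the players can simulate such a shuffle at almost no cost, and we obtain a tight bound. Let $R(n,t,\epsilon)$ be the least positive number of rounds in which Byzantine agreement can be solved with error at most $\epsilon$.

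\begin{theorem}\label{thm:rounds}
Let $1\le t<n/3$ and $0<\epsilon\le 1/n$, and put $\Lambda=\frac{\log(1/\epsilon)}{\log(n/t)}$. Then
\[
R(n,t,\epsilon)=\Theta(\min\{t,\Lambda\}).
\]
If moreover $t=o(n)$, $\epsilon=n^{-\omega(1)}$ and $\Lambda\le t/6$, then $R(n,t,\epsilon)=(1+o(1))\Lambda$.
\end{theorem}

For $t=\Omega(n)$ and $\epsilon=n^{-\Theta(1)}$ the answer is $\Theta(\log n)$. So the logarithmic round complexity of~\cite{BPV,GPV} cannot be improved if agreement is to be reached with high probability. Our results do not determine the round complexity for constant error, or the expected number of rounds.

\paragraph{Moving to the boundary}
The coalition theorems mentioned above push a Boolean function towards one of its values. An adversary who wants disagreement must instead reach the \emph{boundary} between the two values, where a single player can show different outcomes to different recipients. It must also do so repeatedly, without letting the protocol learn who is faulty.

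Let $\mu$ be a product distribution with full support on a finite set $\Omega=\Omega_1\times\dots\times\Omega_n$, and let $f\colon\Omega\to\{0,1\}$. A coordinate $i$ is \emph{pivotal} at $x$ if $f(x)=1$ and some change of $x_i$ alone makes $f$ equal to $0$. For $T\subseteq[n]$, let $E_T$ be the operator that averages over the coordinates in $T$, and put $\Var_T(f)=\|f-E_Tf\|^2$, with the norm of $L^2(\mu)$. For a distribution $\nu$ on $\Omega$, let $\nu(x_{\bar T})$ be the probability that a sample from $\nu$ agrees with $x$ outside $T$.

\begin{theorem}[Single round]\label{thm:single}
Let $C\subseteq[n]$ satisfy $V:=\Var_C(f)>0$. Let $N$ be a positive integer, let $0<\gamma\le1/N$, and let $T\subseteq C$ contain each element of $C$ independently with probability $\gamma$. There is a distribution $\nu$ on $\Omega$, and for each $x$ in its support a set $S(x)\subseteq C$ of coordinates pivotal at $x$, such that $1\le|S(x)|\le N$ and
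\[
\Ex_{T}\ \Ex_{x\sim\nu}\left[\frac{\nu(x_{\bar T})}{\mu(x_{\bar T})}\cdot\frac1{|S(x)|}\right]\le\frac{8}{\gamma NV}.
\]
\end{theorem}

The basic case is $C=[n]$ and $N=1$. It gives one distribution $\nu$ on the boundary whose likelihood ratio, seen from outside a random coalition, is at most $8/(\gamma\Var(f))$ on average. The coalition can try to complete the honest coordinates to a sample from $\nu$, and $\nu$ is the same for all coalitions.

\begin{example}
Let $f$ be the majority of an odd number of uniform bits, and let $\nu$ be uniform on the strings with $(n+1)/2$ ones. These strings have measure $\Theta(n^{-1/2})$, so an adversary cannot afford to wait for one. Once a constant fraction $\gamma$ of the coordinates is hidden, the average likelihood ratio is only $O(\gamma^{-1/2})$.
\end{example}

\paragraph{Paper organization}
Section~\ref{sec:single} proves Theorem~\ref{thm:single}. Section~\ref{sec:multi} derives Theorems~\ref{thm:coin} and~\ref{thm:BA} from it. Section~\ref{sec:protocol} gives the matching protocol and proves Theorem~\ref{thm:rounds}. Section~\ref{sec:conclusion} lists some remaining questions. Throughout, $\log$ is to base $2$.

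\section{Single Round Case: Proof of Theorem~\ref{thm:single}}\label{sec:single}

We choose $\nu$ to minimize the average likelihood ratio. If the minimum were large, the optimality condition would give a small and smooth function that is at least $1$ on the boundary. Such a function would let us pass from $f=0$ to $f=1$ too cheaply, contradicting the Poincar\'e inequality.

We use the Efron--Stein decomposition~\cite[Section~8.3]{OD}. Every $g\colon\Omega\to\mathbb R$ is an orthogonal sum $g=\sum_{J\subseteq[n]}g^{=J}$, and $E_Tg=\sum_{J\cap T=\emptyset}g^{=J}$. Hence $\Var_T(g)=\sum_{J\cap T\ne\emptyset}\|g^{=J}\|^2$, and
\begin{equation}\label{eq:subadd}
\Var_{T\cup T'}(g)\le\Var_T(g)+\Var_{T'}(g).
\end{equation}
We write
\[
I_i(g):=\Var_{\{i\}}(g)=\tfrac12\Ex\bigl[(g(x)-g(y))^2\bigr],
\]
where $x\sim\mu$ and $y$ is obtained from $x$ by resampling the $i$-th coordinate. A \emph{density} is a function $\phi\ge0$ with $\Ex_\mu\phi=1$. If $\nu=\phi\mu$, then $\nu(x_{\bar T})/\mu(x_{\bar T})=E_T\phi(x)$.

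\subsection{The Equilibrium Measure}

Let $K=\Ex_TE_T$, with $T$ as in the theorem. This operator is self-adjoint, preserves nonnegativity, and multiplies $g^{=J}$ by $\kappa_J=(1-\gamma)^{|J\cap C|}$. For $\nu=\phi\mu$,
\begin{equation}\label{eq:energy}
\Ex_T\ \Ex_{x\sim\nu}\frac{\nu(x_{\bar T})}{\mu(x_{\bar T})}=\langle\phi,K\phi\rangle=\sum_J\kappa_J\|\phi^{=J}\|^2\ge1.
\end{equation}
Minimizing such an energy is the classical construction of an equilibrium measure in potential theory. See~\cite{BPP} for its use with hitting probabilities.

\begin{lemma}\label{lem:potential}
Let $H\subseteq\Omega$ be nonempty, and let $M$ be the minimum of $\langle\phi,K\phi\rangle$ over densities supported on $H$. There is a function $u\ge0$ such that
\[
u\ge1\text{ on }H,\qquad\|u\|^2\le\frac1M,\qquad\sum_{i\in C}I_i(u)\le\frac1{\gamma M}.
\]
\end{lemma}

\begin{proof}
Let $\phi$ be a minimizer, and put $u=K\phi/M$. For any density $\psi$ supported on $H$, the derivative of the energy at $\phi$ in the direction $\psi-\phi$ is nonnegative, so $\langle\psi,K\phi\rangle\ge M$. Taking $\psi$ to be supported on one point shows that $u\ge1$ on $H$.

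Since $\kappa_J\le1$, we have $\|u\|^2=M^{-2}\sum_J\kappa_J^2\|\phi^{=J}\|^2\le1/M$. Since $k(1-\gamma)^k\le ke^{-\gamma k}\le1/\gamma$ for every $k\ge0$,
\[
\sum_{i\in C}I_i(u)=\frac1{M^2}\sum_J|J\cap C|\,\kappa_J^2\,\|\phi^{=J}\|^2\le\frac1{\gamma M^2}\sum_J\kappa_J\|\phi^{=J}\|^2=\frac1{\gamma M}.\qedhere
\]
\end{proof}

\subsection{Finishing the Proof: Few or Many Pivotal Coordinates}

Let $d(x)$ be the number of coordinates of $C$ that are pivotal at $x$, and put
\[
H=\{x:d(x)\ge N\},\qquad F=\Ex_{x\sim\mu}\bigl[d(x)\one_{x\notin H}\bigr].
\]

\paragraph{Case I: $F\ge V/4$.}
Let $\nu$ have density $\phi(x)=d(x)\one_{x\notin H}/F$, and let $S(x)$ consist of all the coordinates of $C$ that are pivotal at $x$. For every $T$,
\[
\Ex_{x\sim\nu}\frac{E_T\phi(x)}{d(x)}\le\frac1F\Ex_{x\sim\mu}E_T\phi(x)=\frac1F\le\frac4V.
\]
This suffices because $\gamma N\le1$.

\paragraph{Case II: $F<V/4$.}
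Let $u$ be given by Lemma~\ref{lem:potential}, or let $u=0$ if $H$ is empty. Put $g=f\cdot\max\{1-u,0\}$. Then $0\le g\le1$, $|f-g|\le u$, and $g$ vanishes on $H$.

Suppose that $x$ and $y$ differ only in the coordinate $i\in C$. If $f(x)=f(y)$, then $|g(x)-g(y)|\le|u(x)-u(y)|$. If $f(x)=1$ and $f(y)=0$, then $i$ is pivotal at $x$ and $|g(x)-g(y)|=g(x)\le\one_{x\notin H}$. The remaining case is symmetric. Therefore
\[
I_i(g)\le I_i(u)+\Pr_{x\sim\mu}[i\text{ is pivotal at }x\text{ and }x\notin H].
\]
Summing over $i\in C$ and using~\eqref{eq:subadd}, we get
\[
V\le2\Var_C(g)+2\Var_C(f-g)\le2\sum_{i\in C}I_i(u)+2F+2\|u\|^2.
\]
As $2F<V/2$, the function $u$ is not zero, and so $H$ is nonempty. Lemma~\ref{lem:potential} now gives $V/2\le4/(\gamma M)$, that is, $M\le8/(\gamma V)$. Let $\nu$ be the minimizing distribution on $H$, and let $S(x)$ consist of any $N$ coordinates of $C$ that are pivotal at $x$. By~\eqref{eq:energy}, the expectation in the theorem equals $M/N\le8/(\gamma NV)$. \qed

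\section{Multi-Round Protocols: Proofs of Theorems~\ref{thm:coin} and~\ref{thm:BA}}\label{sec:multi}

We first fix the model. At each time $j\in\{0,\dots,r\}$, player $i$ has a \emph{state} $s_i$, which records $j$. A \emph{configuration} is any vector $s=(s_1,\dots,s_n)$ of states with the same time. In the next round, player $i$ independently draws a \emph{move} $x_i$ from a finitely supported distribution determined by $s_i$. We write $\mu^s$ for the resulting product distribution, restricted to its support. The pair $(s_i,x_i)$ determines the messages that $i$ sends. Its new state is a function of $s_i$, $x_i$ and the messages it receives, whatever these are. If everyone follows the protocol, the new configuration is denoted $\nxt(s,x)$. At time $r$, player $i$ independently outputs $1$ with some probability $o_i(s_i)$, and otherwise outputs $0$.

The adversary sees the honest moves of a round before it sends that round's messages.

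\begin{remark}
It is enough for the adversary to eavesdrop. A player with private coins can equivalently redraw them in every round, conditioned on its input and on what it has sent and received. Its move can then be taken to be its list of outgoing messages.
\end{remark}

\paragraph{The argument for deterministic protocols:}
The bivalence proof of the $t+1$ bound~\cite{AT} maintains two configurations that differ in one player and lead to different outputs. That player acts towards some recipients as in the first configuration, and towards the others as in the second. A hybrid argument over the recipients produces a new such pair. Only one faulty player is needed per round, and a random coalition contains all of them with probability $\Omega(t/n)^r$.

\paragraph{What fails for randomized protocols:}
As in~\cite{BB}, each round now defines a Boolean function of the moves, and the adversary needs the moves to land on its boundary. Using a fresh group of $t/r$ players in each round to arrange this loses a power of $r$ per round. Reusing one group is also problematic. Its earlier behavior may depend on its identity, and then the later functions may avoid its members.

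\paragraph{How we overcome the problem:}
In~\cite{RSZ,FHHHZ}, it is essential that the distribution of the coalition does not depend on the function. We also need the converse: the distribution of the execution that we aim for should not depend on the coalition. Theorem~\ref{thm:single} provides such a distribution, which we call the \emph{plan}. One random set of players adjusts its moves so as to follow the plan. A second random set supplies the one player per round who sends inconsistent messages. With $N=1$, each of these costs a factor $\Omega(t/n)$ per round, which already gives $2^{-O(r)}$ for $t=\Omega(n)$.

To pay only once, we use the sets $S(x)$. Reaching $x$ costs a factor of about $|S(x)|$, and having $|S(x)|$ pivotal players to choose from refunds it. The refund is lost if the same players appear in many of these sets. So whenever players appear in such a set, we raise their probability of being among those who adjust their moves. This makes later sets containing them smaller.

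\subsection{Open Configurations}

Define the \emph{value} $v(s)\in\{0,1\}$ of a configuration by backward induction. At time $r$, say that player $i$ \emph{leans to $1$} if $o_i(s_i)\ge1/2$, and otherwise that it leans to $0$. Let $v(s)=1$ if and only if more than $n/2$ players lean to $1$. At earlier times, put
\[
f_s(x)=v(\nxt(s,x)),\qquad\pi(s)=\Ex_{x\sim\mu^s}f_s(x),
\]
and let $v(s)=1$ if and only if $\pi(s)\ge1/2$.

An \emph{$i$-variant} of $(s,x)$ is any configuration that results when all players other than $i$ follow the protocol with the moves $x$, while $i$ sends arbitrary messages and adopts an arbitrary state. We say that $i$ is \emph{decisive} at $(s,x)$ if there are $i$-variants of both values. A coordinate that is pivotal for $f_s$ at $x$ is decisive at $(s,x)$.

\begin{definition}
A configuration at time $r$ is \emph{open} if exactly $\lfloor n/2\rfloor$ players lean to $1$. A configuration $s$ at an earlier time is \emph{open} if one of the following holds:
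\begin{itemize}
\item Condition I: $1/4\le\pi(s)\le3/4$.
\item Condition II: some player $a$ is decisive at $(s,x)$ with probability at least $1/2$ over $x\sim\mu^s$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:open}
If $i$ is decisive at $(s,x)$, then some $i$-variant of $(s,x)$ is open.
\end{lemma}

\begin{proof}
Player $i$ chooses its message to each recipient separately, so the $i$-variants form a product set. Changing one state at a time, we find $i$-variants $w,w'$ that differ only in the state of one player $a$, with $v(w)=0$ and $v(w')=1$. If their time is $r$, then $w$ is open.

Otherwise, suppose that neither satisfies Condition~I. Then $\pi(w)<1/4$ and $\pi(w')>3/4$. Couple $y\sim\mu^w$ and $y'\sim\mu^{w'}$ so that they agree outside coordinate $a$. With probability more than $1/2$, we have $f_w(y)=0$ and $f_{w'}(y')=1$. Both $\nxt(w,y)$ and $\nxt(w',y')$ are $a$-variants of $(w,y)$. Hence $w$ satisfies Condition~II.
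\end{proof}

\subsection{The Plan}

Let $L$ be the integer for which $\beta:=2^{-L}$ satisfies
\[
\frac t{40n}<\beta\le\frac t{20n}.
\]
Since $t\le n/3$, we have $6\le L\le5\log(n/t)$. Fix a configuration $s^*$ at a time $j_0-1<r$ with $V^*:=\Var(f_{s^*})>0$. We define a random continuation from $s^*$ that makes no reference to a coalition.

Every player has a \emph{level} in $\{1,2,4,\dots,2^L\}$, initially $2^L$. For $j=j_0,\dots,r$, do the following, where $s$ denotes the current configuration. All choices that are not random are made by a fixed rule.

\begin{enumerate}
\item Suppose that $j=j_0$ or that $s$ satisfies Condition~I. The levels partition the players into at most $L+1$ classes. By~\eqref{eq:subadd}, some class $C_j$, of level $N_j$, has
\[
\Var_{C_j}(f_s)\ge\frac{\Var(f_s)}{L+1}.
\]
Apply Theorem~\ref{thm:single} to $f_s$ with $C=C_j$, $N=N_j$ and $\gamma=1/(LN_j)$, obtaining $\nu_j$ and the sets $S(x)$.

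Otherwise $s$ satisfies Condition~II, with a player $a$. Let $\nu_j$ be $\mu^s$ conditioned on $a$ being decisive, and put $S(x)=\{a\}$, $C_j=\emptyset$ and $N_j=1$.

\item Draw $x^j\sim\nu_j$, put $S_j=S(x^j)$, and draw $i_j$ uniformly from $S_j$.

\item Move to an open $i_j$-variant of $(s,x^j)$, which exists by Lemma~\ref{lem:open}.

\item If $|S_j|\ge2$, set the level of every member of $S_j$ to the largest power of $2$ that is less than $|S_j|$.
\end{enumerate}

The \emph{plan} is the random sequence $\tau=(x^j,i_j)_{j=j_0}^r$, and we write $Q(\tau)$ for its probability. It always ends in an open configuration. In Step~4 the new level is at least $|S_j|/2$, and it is lower than the old one because $|S_j|\le N_j$. Consequently,
\begin{equation}\label{eq:overlap}
\text{every player belongs to at most $L$ of the sets $S_j$ with $|S_j|\ge2$.}
\end{equation}

\subsection{Following the Plan}

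Let $U_1,\dots,U_n$ be independent and uniform in $[0,1]$, and put $T_*=\{k:U_k\le\beta/L\}$. Independently, let $A$ contain each player independently with probability $\beta$. If $|T_*\cup A|\le t$, the coalition $B$ is a uniformly random superset of $T_*\cup A$ of size $t$. Otherwise $B$ is a uniformly random set of size $t$, and the adversary gives up. By symmetry, $B$ is uniformly distributed. An adversary who is handed a uniform $B$ can sample $(U,A)$ conditioned on it. None of this depends on $s^*$.

In round $j$, the earlier part of the plan determines $s$, $C_j$, $N_j$ and $\nu_j$. Put
\[
T_j=\{k\in C_j:U_k\le1/(LN_j)\}.
\]
The adversary acts as follows.
\begin{enumerate}
\item It gives up unless $T_j\subseteq T_*\cup A$.
\item All players outside $T_j$, faulty or not, draw their moves as the protocol prescribes. The adversary gives up if these moves have probability $0$ under $\nu_j$. Otherwise it completes them to $x^j$ by sampling from $\nu_j$ conditioned on them.
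\item It gives up if $S_j\cap A$ is empty. Otherwise it picks $i_j$ uniformly from $S_j\cap A$.
\item Player $i_j$ sends the messages, and adopts the state, that produce the variant specified by the plan. All other players send the messages prescribed by their states and moves.
\end{enumerate}

\begin{proposition}\label{prop:follow}
Starting from $s^*$, this adversary reaches an open configuration at time $r$ with probability at least
\[
\frac{V^*}5\left(\frac{\beta}{2^{21}L^3}\right)^r.
\]
\end{proposition}

\begin{proof}
For a plan $\tau$ and a vector $U$, define
\[
\rho_j=\frac{\nu_j\bigl(x^j_{\bar T_j}\bigr)}{\mu^{s}\bigl(x^j_{\bar T_j}\bigr)}\cdot\frac1{|S_j|},\qquad
Y=\Bigl(\bigcup_jT_j\Bigr)\setminus T_*,\qquad X=Y\cup\{i_{j_0},\dots,i_r\},
\]
where $s$ is the configuration before round $j$. Fix $U$ and $A$ such that $X\subseteq A$ and $|T_*\cup A|\le t$. The adversary then produces exactly $\tau$ with probability
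\[
\prod_j\left(\mu^s\bigl(x^j_{\bar T_j}\bigr)\cdot\frac{\nu_j(x^j)}{\nu_j\bigl(x^j_{\bar T_j}\bigr)}\cdot\frac1{|S_j\cap A|}\right)=\frac{Q(\tau)}{\prod_j\rho_j\,|S_j\cap A|},
\]
because $Q(\tau)=\prod_j\nu_j(x^j)/|S_j|$. For a fixed set $X$ and any function $g$, we have $\Ex_A[\one_{X\subseteq A}\,g(A)]=\beta^{|X|}\Ex_A[g(A\cup X)]$. Summing over $\tau$, the probability of never giving up is therefore
\begin{equation}\label{eq:success}
\Ex_{\tau\sim Q,\,U,\,A}\left[\one_{|T_*\cup A\cup X|\le t}\cdot\frac{\beta^{|X|}}{\prod_j\rho_j\cdot\prod_j|S_j\cap(A\cup X)|}\right],
\end{equation}
where now $\tau$, $U$ and $A$ are \emph{independent}. We bound four expectations in this probability space.

First, consider a round in which Theorem~\ref{thm:single} was applied. Given the earlier part of $\tau$, the set $T_j$ contains each member of $C_j$ independently with probability $1/(LN_j)$, and it is independent of $x^j$. So the conditional expectation of $\rho_j$ is at most
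\[
\frac{8L(L+1)}{\Var(f_s)}\le\frac{10L^2}{\Var(f_s)}.
\]
Here $\Var(f_s)=V^*$ if $j=j_0$, and $\Var(f_s)\ge3/16$ otherwise. In the remaining rounds, $\rho_j\le2$. Put $\rho'_j=1$ for $j<j_0$, $\rho'_{j_0}=V^*\rho_{j_0}$, and $\rho'_j=\rho_j$ for $j>j_0$. Then $\Ex\sum_{j=1}^r\rho'_j\le60L^2r$.

Second, a player $k$ can belong to $Y$ only if its level was lowered in some round $j$ with $U_k\le2/(L|S_j|)$. Each round lowers at most $|S_j|$ players, so $\Ex|Y|\le2r/L$.

Third, $|S_j|\le1/\beta$, so $\Ex\sum_j|S_j\cap A|\le r$. Fourth, $\Ex|T_*\cup A|\le2\beta n$.

By Markov's inequality, with probability at least $1/5$ all of the following hold:
\[
\sum_{j=1}^r\rho'_j\le300L^2r,\qquad|Y|\le\frac{10r}L,\qquad\sum_j|S_j\cap A|\le5r,\qquad|T_*\cup A|\le10\beta n.
\]
Assume that they do. Then $|X|\le r+10r/L\le3r$. Hence $|T_*\cup A\cup X|\le t/2+3r\le t$, and $\beta^{|X|}\ge(2^{-10}\beta)^r$. By the AM--GM inequality, $\prod_j\rho_j\le(300L^2)^r/V^*$.

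Finally, put $a_j=|S_j\cap(A\cup X)|$ for $j\ge j_0$, and $a_j=1$ for $j<j_0$. The rounds with $j<j_0$ or $|S_j|=1$ contribute at most $r$ to $\sum_ja_j$. By~\eqref{eq:overlap},
\[
\sum_{j=1}^ra_j\le r+5r+L|X|\le(L+16)r\le4Lr,
\]
and so $\prod_ja_j\le(4L)^r$. Since $2^{10}\cdot300\cdot4\le2^{21}$, substituting these bounds into~\eqref{eq:success} proves the proposition.
\end{proof}

\subsection{Finishing the Proofs}

\begin{proof}[Proof of Theorem~\ref{thm:coin}]
Let $s^0,\dots,s^r$ be the configurations of an execution without faults, and let $\eta$ be the probability that two players disagree in it. Two given players both lie outside a uniform coalition with probability at least $1/3$. So if $\eta\ge p/2$, a coalition that follows the protocol causes disagreement with probability at least $p/6$. We may therefore assume that $\eta<p/2$.

If $v(s^r)=0$, then there are two players $k,k'$ who lean to $0$. Given $s^r$, the probability that all players output $1$ is then at most $o_ko_{k'}\le o_k(1-o_{k'})$, which is at most the probability of disagreement. Hence $\Pr[v(s^r)=1]\ge p-\eta\ge p/2$. In the same way, $\Pr[v(s^r)=0]\ge p/2$.

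Since $s^0$ is fixed, some $j_0$ has $\Pr[v(s^{j_0})\ne v(s^{j_0-1})]\ge p/(2r)$. Given $s^{j_0-1}=s$, this event has probability $\min\{\pi(s),1-\pi(s)\}\le2\Var(f_s)$. Thus
\[
\Ex\Var\bigl(f_{s^{j_0-1}}\bigr)\ge\frac p{4r}.
\]
The coalition follows the protocol for $j_0-1$ rounds, so that $s^*=s^{j_0-1}$ is independent of $(U,A,B)$. If $\Var(f_{s^*})>0$, it then acts as in Proposition~\ref{prop:follow}.

In an open configuration at time $r$, at least $\lfloor n/2\rfloor>t$ players lean to each value. So there are honest players $k,k'$ with $o_k\ge1/2>o_{k'}$, and they disagree with probability $\frac12+2(o_k-\frac12)(\frac12-o_{k'})\ge\frac12$. Altogether, the probability of disagreement is at least
\[
\frac p{40r}\left(\frac\beta{2^{21}L^3}\right)^r.
\]
The theorem follows from $40r\le40^r$, $\beta>t/(40n)$ and $L\le5\log(n/t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BA}]
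We may assume that the error $\epsilon$ is at most $1/4$. Let each player draw its input as part of its first move, choosing $1$ with probability $\theta$. Without faults, the probability that player $1$ outputs $1$ is continuous in $\theta$. It is at most $1/4$ for $\theta=0$ and at least $3/4$ for $\theta=1$. Choose $\theta$ so that it equals $1/2$. The players disagree with probability at most $1/4$, so the resulting protocol is a $\frac14$-coin. Every attack on this coin is a mixture of attacks on the agreement protocol with fixed inputs. Hence $\epsilon$ is at least the probability given by Theorem~\ref{thm:coin}.
\end{proof}

\section{A Matching Protocol: Proof of Theorem~\ref{thm:rounds}}\label{sec:protocol}

The protocol in this section is assembled from known ideas. Committees are eliminated as in Russell and Zuckerman~\cite{RZ}, and each committee settles its own status as in~\cite{BPV,GPV}. We give the details because we need the dependence on $\epsilon$ and $t$. Put $\alpha=t/n<1/3$.

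\subsection{Agreement with Given Committees}\label{sec:committee}

We use the theorem of Pease, Shostak and Lamport~\cite{PSL}: more than $3k$ players, of whom at most $k$ are faulty, can solve Byzantine agreement deterministically in $k+1$ rounds.

A \emph{committee} is a list of $3k+1$ seats, each held by a player, with repetitions allowed. It is \emph{good} if at most $k$ seats are held by faulty players. Every player holds a bit, initially its input. The following \emph{phase} takes $k+4$ rounds. It is a phase of the king protocol~\cite{BGP}, with a committee in place of the king.
\begin{enumerate}
\item Every player sends its bit to all. A player who receives $b$ at least $n-t$ times \emph{proposes} $b$.
\item Every player sends its proposal, if any, to all. A player who receives more than $t$ proposals for $b$ sets its bit to $b$. If it receives at least $n-t$, it is \emph{firm} in this phase.
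\item The seats run the protocol of~\cite{PSL} on their holders' bits.
\item Every seat sends the result to all. Players who are not firm adopt the majority of these results.
\end{enumerate}

If the honest players begin with the same bit, they are all firm and keep it, whatever the committee. If the committee is good, they end with the same bit. Indeed, any two sets of $n-t$ players share an honest player, so all honest proposals are equal. If no honest player is firm, all adopt the committee's result. If one is firm on $b$, then at least $n-2t>t$ honest players proposed $b$. All honest players then hold $b$ after Step~2, and the committee's result is $b$.

A \emph{schedule} is a sequence of $m$ committees, and running it means running the $m$ phases in order. It is \emph{bad} if none of its committees is good. Every schedule preserves unanimity, and every schedule that is not bad solves agreement. For a fixed coalition and independent uniform seats, a schedule is bad with probability at most
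\[
\left(\binom{3k+1}{k+1}\alpha^{k+1}\right)^m\le\bigl(8^k\alpha^{k+1}\bigr)^m=:\delta.
\]
The same estimate holds for one fixed committee of distinct players and a uniform coalition. This gives the bound $(8t/n)^{r-3}$ quoted in the introduction.

\subsection{Choosing a Schedule}

\begin{lemma}\label{lem:select}
Suppose that $h:=3\ln(4n/\epsilon)\le n/2$ and $\delta\le\epsilon^{1+6\alpha}/(384n^4)$. Then $R(n,t,\epsilon)\le m(k+4)+2$.
\end{lemma}

\begin{proof}
Put $q=\lceil n/h\rceil$, $\sigma=(1-1/q)^n$ and $M=\lceil n^2/\sigma\rceil$. Then $2\le q\le n$ and $e^{-2h}\le\sigma\le e^{-h/2}$. A \emph{candidate} is a schedule together with a tag $y\in[q]^n$. It \emph{survives} $z\in[q]^n$ if $y_i\ne z_i$ for all $i$. There is a list of $M$ candidates such that
\begin{itemize}
\item[(a)] for every $z$, some candidate survives $z$;
\item[(b)] for every coalition of at most $t$ players, at most $Z:=2n+6M\delta$ candidates have bad schedules.
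\end{itemize}
Indeed, for a uniformly random list, (a) fails with probability at most $q^ne^{-M\sigma}\le n^ne^{-n^2}<1/2$. By the Chernoff bound, (b) fails with probability at most $2^n2^{-Z}<1/2$. Fix such a list.

In the first round, player $i$ sends a uniform \emph{veto} $z_i\in[q]$ to all. In the second, every player forwards to all the vetoes it received. A player \emph{accepts} a value as the veto of $i$ if at least $n-t$ players forward it. Every honest veto is accepted by all honest players. No two honest players accept different vetoes from the same sender.

The players now run each candidate's schedule twice, with all runs in parallel. The first run is on their inputs. In the second, a player starts with $0$ if it accepted a veto $z_i$ equal to the candidate's $y_i$, and with $1$ otherwise. Each player finds the first candidate whose second run returned $1$, and outputs the result of that candidate's first run. If there is none, it outputs $0$.

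Suppose that every candidate with a bad schedule is hit by an honest veto. Its second run then returns $0$ to all honest players. For the other candidates, both runs solve agreement. By (a), some candidate is hit by no veto that any honest player accepted, and its second run returns $1$. So all honest players choose the same candidate, its schedule is not bad, and the protocol succeeds.

By (b), the supposition fails with probability at most
\[
Z\sigma^{1-\alpha}\le2n\sigma^{2/3}+12n^2\delta\sigma^{-\alpha}\le\frac\epsilon2+12n^2\delta\left(\frac{4n}\epsilon\right)^{6\alpha}\le\epsilon.\qedhere
\]
\end{proof}

\subsection{Finishing the Proof: Combining the Two Bounds}

Write $R=R(n,t,\epsilon)$, and note that $\Lambda\ge1$ because $\epsilon\le1/n$. If $R\le t/6$, then Theorem~\ref{thm:BA} gives
\[
\log(1/\epsilon)\le R\bigl(\log(n/t)+3\log\log(n/t)+O(1)\bigr).
\]
So either $R>t/6$ or $R=\Omega(\Lambda)$. In the latter case, $R\ge(1-o(1))\Lambda$ when $t=o(n)$. This proves both lower bounds.

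For the upper bounds, $R\le t+1$ by~\cite{PSL}. If $h>n/2$, then $t\ln(n/t)\le n=O(\log(1/\epsilon))$, so $t=O(\Lambda)$ and we are done. Otherwise apply Lemma~\ref{lem:select} with $k=0$. Then $\delta=\alpha^m$, and $m=O(\Lambda)$ suffices.

Finally, suppose that $t=o(n)$, $\epsilon=n^{-\omega(1)}$ and $\Lambda\le t/6$. Then $\Lambda\to\infty$. Also $\ln(1/\epsilon)\le t\ln(n/t)=o(n)$, so $h\le n/2$ for large $n$. Apply Lemma~\ref{lem:select} with $m=1$ and
\[
k=\left\lceil\frac{(1+6\alpha)\log(1/\epsilon)+\log(384n^4)}{\log(1/(8\alpha))}\right\rceil=(1+o(1))\Lambda.
\]
This gives $R\le k+6$. \qed

\section{Concluding Remarks and Open Problems}\label{sec:conclusion}

\begin{itemize}
\item Theorem~\ref{thm:BA} holds for every error, but we match it only for $\epsilon\le1/n$. For constant error it gives only a constant number of rounds. A uniformly random coalition cannot do better, since a fixed committee defeats it. In that regime the coalition has to be chosen with the protocol in mind, and this paper does not address it.

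\item Our attack ends with the players split evenly between the two values. Thus the lower bound is not caused by a few confused players. When outputs are determined by final states, at least $n/6-1$ honest players output each bit.

\item For random coalitions, the optimal decay of the error per round lies between $\Omega\bigl(\frac t{n\log^3(n/t)}\bigr)$ and $O(t/n)$. We do not know whether the logarithmic factor can be removed.

\item The classical bound needs only crash faults. Our adversary chooses its moves after seeing the honest ones, and it samples from an equilibrium measure, for which we give no efficient algorithm. Does the exponential lower bound hold for efficient adversaries against protocols whose coins are public?
\end{itemize}

\end{document}
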